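\documentclass[a4paper,11pt]{amsart}

\usepackage[a4paper,hmargin={2.3cm,2.3cm},vmargin={2.5cm,2.5cm}]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[square]{natbib}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\theoremstyle{definition}
\newtheorem{examples}[theorem]{Examples}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\ap}{ap}
\DeclareMathOperator{\lam}{lam}
\DeclareMathOperator{\Th}{Th}
\DeclareMathOperator{\Down}{Down}
\newcommand{\core}{\mathcal{C}}
\newcommand{\calQ}{\mathcal{Q}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Bool}{\mathbb{B}}
\newcommand{\Inf}{\mathrm{Inf}}
\newcommand{\fru}{\mathfrak{u}}
\newcommand{\frw}{\mathfrak{w}}
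\newcommand{\frx}{\mathfrak{x}}
\newcommand{\upc}{{\uparrow}}
\newcommand{\downc}{{\downarrow}}
\newcommand{\res}{{\upharpoonright}}
\newcommand{\eqv}[2]{[\![#1=#2]\!]}
\newcommand{\tB}{\mathsf{B}}
\newcommand{\tE}{\mathsf{E}}
\newcommand{\tF}{\mathsf{F}}
\newcommand{\tI}{\mathsf{I}}
\newcommand{\tJ}{\mathsf{J}}
\newcommand{\tK}{\mathsf{K}}
\newcommand{\tL}{\mathsf{L}}
\newcommand{\tP}{\mathsf{P}}
\newcommand{\tS}{\mathsf{S}}
\newcommand{\tT}{\mathsf{T}}
\newcommand{\tU}{\mathsf{U}}
\newcommand{\num}[1]{\overline{#1}}
\newcommand{\suc}{\mathsf{succ}}

\begin{document}

\title{Complete distributivity and the incompleteness of Scott semantics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Injective spaces were introduced in order to model the untyped $\lambda$-calculus, and continuous metric spaces are their quantitative counterpart. We ask whether such a model can validate the provable equations and nothing else. We show that every reflexive directed complete ordered set contains a canonical totally algebraic lattice, on which application is the meet, and that the top of this lattice is denoted by a closed term which does not depend on the model. It follows that the theory of every non-trivial model of this kind is $\Pi^0_2$-hard. This answers in the negative the question of Honsell and Ronchi Della Rocca whether $\lambda\beta$ or $\lambda\beta\eta$ is the theory of a Scott-continuous model, and it proves the conjecture of Berline, Manzonetto and Salibra that no such theory is recursively enumerable. The same conclusion holds for continuous metric spaces and for stable and strongly stable models. Finally, we show that the answer changes if continuity refers to increasing sequences only: both $\lambda\beta$ and $\lambda\beta\eta$ are theories of reflexive $\omega$-cpos.
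\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

The paper \citep{Hof10} sets out from the duality between ordered sets and totally algebraic lattices, that is, lattices of down-sets, in the form given to it in \citep{RW94}. It carries this duality over to topological and approach spaces by means of ultrafilter convergence, and along the way it sets up a metric version of domain theory. In particular it shows that the injective approach spaces, called \emph{continuous metric spaces} there, form a Cartesian closed category, just as the injective T$_0$-spaces do. Now, Scott's reason for wanting such a category was to solve the equation $D\cong[D\to D]$, and thereby to give a meaning to the untyped $\lambda$-calculus \citep{Sco72}. It is therefore natural to ask how faithful this meaning can be. Every \emph{reflexive} object, that is, every object which has its own function space as a retract, validates the equations of $\lambda\beta$; and it validates those of $\lambda\beta\eta$ if the retraction is an isomorphism. Is there one which validates nothing else?

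For the classical category of directed complete ordered sets (dcpos) and Scott-continuous maps, this is a question of Honsell and Ronchi Della Rocca. It dates from the 1980s and is Problem~22 of \citep{TLCA}; see also \citep{HR92}. The previous results I am aware of either change the category or restrict the models. Di Gianantonio, Honsell and Plotkin obtained a model with theory $\lambda\beta\eta$ by weakening continuity to preservation of suprema of $\omega_1$-chains \citep{DHP95}. On the negative side, the closed terms of an ordered model with theory $\lambda\beta$ or $\lambda\beta\eta$ must form an antichain \citep{Sel03}; $\lambda\beta$ is not the theory of a graph model \citep{BS08}; and the case of $\lambda\beta\eta$ and extensional reflexive Scott domains is treated in \citep{CS09}. Berline, Manzonetto and Salibra excluded the effective models, and conjectured that no model in Scott's semantics, or in its stable and strongly stable refinements, has a recursively enumerable theory \citep{BMS09}. The question has also been raised for the least sensible theory $\mathcal H$ in place of $\lambda\beta$ \citep{BCS13}. We settle all of these questions, and their metric analogue, at once.

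\begin{theoremA}
The equational theory of every reflexive dcpo with more than one element is $\Pi^0_2$-hard. In particular it is not recursively enumerable, and it is none of $\lambda\beta$, $\lambda\beta\eta$, $\mathcal H$ and $\mathcal H\eta$. The same holds for reflexive continuous metric spaces, and for stable and strongly stable models.
\end{theoremA}

The bound cannot be improved, since the theory of Scott's $D_\infty$ is $\Pi^0_2$-complete \citep[Chapters 16 and 19]{Bar84}. The dcpos in Theorem~A are not assumed to be algebraic or continuous, so no finite approximations are available. Their place is taken by the two ingredients of \citep{Hof10} mentioned above, totally algebraic lattices and ultrafilter convergence.

In Section~\ref{SecCore} we single out the elements $k$ of a model whose up-set is a subalgebra, and call the set of these the \emph{core}. In Sections~\ref{SecBottom} and~\ref{SecLattice} we show that the core of a reflexive dcpo is the lattice of down-sets of an ordered set with finite principal down-sets. In particular it has a top. In Section~\ref{SecTerm} we write down a test which returns the identity on each numeral, but returns an element of the core on each limit point of an ultrafilter of numerals. The loop which applies this test to $0,1,2,\dots$ never fails, and yet continuity forces its value to be the top of the core. Thus one fixed term denotes the least closed term in every model, and Theorem~A follows quickly. Section~\ref{SecMetric} deals with metric and with stable models.

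At one point of the argument we need the supremum of a directed set which may be uncountable. Section~\ref{SecSequences} shows that this is unavoidable, by improving the result of \citep{DHP95} from $\omega_1$ to $\omega$.

\begin{theoremB}
Both $\lambda\beta$ and $\lambda\beta\eta$ are theories of reflexive objects in the category of $\omega$-cpos and maps preserving suprema of increasing sequences.
\end{theoremB}

Before we begin, the reader should be warned of three things.
\begin{enumerate}
\item We order spaces by specialisation, so that open sets are up-closed. This is opposite to the order used in \citep{Hof10}. All our orders are anti-symmetric and all our approach spaces are separated.
\item Both dcpos and $\omega$-cpos go by the name ``cpo'' in the literature. By Theorems~A and~B, the answer to the question above depends on which is meant.
\item The Axiom of Choice is used freely.
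\end{enumerate}

\section{Ordered models and their cores}\label{SecCore}

A \emph{dcpo} is an ordered set in which every (non-empty) directed subset has a supremum, and a map between dcpos is \emph{continuous} if it preserves these suprema. A subset is \emph{closed} if it is down-closed and closed under directed suprema; the complements of the closed sets form the Scott topology. The continuous endomaps of $D$, ordered pointwise, form a dcpo $[D\to D]$.

Most of our approximations are produced in the following way. Let $g\le f$ be continuous maps $D\to D$ and let $C\subseteq D$ be closed. The \emph{cut of $f$ to $g$ on $C$} is the map which agrees with $g$ on $C$ and with $f$ outside $C$.

\begin{lemma}\label{LemCut}
Every cut is continuous. If $(C_i)_i$ is a down-directed family of closed sets and $f=g$ on $\bigcap_iC_i$, then the cuts of $f$ to $g$ on the sets $C_i$ form a directed family with supremum $f$.
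\end{lemma}
\begin{proof}
A cut is monotone since $C$ is down-closed and $g\le f$. A directed set either lies in $C$ together with its supremum, or lies eventually outside $C$ together with its supremum. This gives continuity. The second assertion is checked pointwise.
\end{proof}

For the $\lambda$-calculus we refer to \citep{Bar84}. We write $\tK=\tT=\lambda xy.x$, $\tF=\lambda xy.y$, $\tS=\lambda xyz.xz(yz)$ and $\tI=\lambda x.x$. The Church numerals are $\num n$, with successor $\suc$. Recall that every term is $\beta$-convertible to one built by application from $\tK$, $\tS$ and its free variables.

By an \emph{ordered model} we mean a $\lambda$-algebra $D$ which is a dcpo in such a way that application $D\times D\to D$ is continuous. Thus every term with parameters in $D$ has a value in $D$, this value depends continuously on the parameters, and $\beta$-convertible terms have the same value. We do not distinguish in notation between a term and its value. The \emph{theory} $\Th(D)$ is the set of equations between closed terms which hold in $D$, and we identify $\lambda$-theories with their sets of closed equations.

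A \emph{reflexive dcpo} is a non-empty dcpo $D$ together with continuous maps
\[
\ap:D\to[D\to D]\qquad\text{and}\qquad\lam:[D\to D]\to D\qquad\text{such that}\qquad\ap\cdot\lam=1.
\]
It is an ordered model with $xy=\ap(x)(y)$, abstraction being interpreted by $\lam$.

The \emph{core} of an ordered model $D$ is the set
\[
\core=\{k\in D\mid k\le\tK,\ k\le\tS,\ k\le kk\}.
\]

\begin{lemma}\label{LemCore}
Let $D$ be an ordered model and $k\in\core$.
\begin{enumerate}
\item The set $\upc k$ contains every term whose parameters lie in $\upc k$. In particular, $k$ is below every closed term.
\item For every $y\in D$, $ky$ is the largest element of $\core$ below both $k$ and $y$. In particular, $ky=k$ if and only if $k\le y$.
\item $\core$ is closed under directed suprema.
\item If $D$ is a reflexive dcpo and $f\in[D\to D]$, then $k\le\lam(f)$ if and only if $\ap(k)\le f$.
\end{enumerate}
\end{lemma}
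\begin{proof}
(1) The set $\upc k$ contains $\tK$ and $\tS$. It is closed under application, since $k\le a,b$ gives $k\le kk\le ab$.

(2) For each term $\Psi(u,v)$ we have $k\le\lambda v.\Psi(k,v)$ by (1), hence $ky\le\Psi(k,y)$. The choices $u$, $v$, $\tK$, $\tS$ and $uv(uv)$ for $\Psi$ show that $ky$ belongs to $\core$ and is below $k$ and $y$. If $q\in\core$ is below $k$ and $y$, then $q\le qq\le ky$.

(3) If $m$ is the supremum of any subset of $\core$, then each member $q$ of this subset satisfies $q\le\tK$, $q\le\tS$ and $q\le qq\le mm$. Hence $m\in\core$.

(4) One implication follows by applying $\ap$. The other follows from $k\le\lambda v.kv=\lam(\ap(k))$.
\end{proof}

\begin{examples}
In Scott's $D_\infty$ the term $(\lambda x.xx)(\lambda x.xx)$ denotes $\bot$, so the core is $\{\bot\}$. In Park's variant \citep{Par76}, the top of the two-element lattice $D_0$ becomes an element $k\neq\bot$ with $ky=k$ for $y\ge k$ and $ky=\bot$ otherwise. This $k$ belongs to the core, and so no closed term denotes $\bot$.
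\end{examples}

Application restricts to the binary meet on $\core$. Our first goal is to show that, in a reflexive dcpo, $\core$ has joins as well. This is where the work lies, since $D$ itself need not have any.

\section{A least element for free}\label{SecBottom}

We did not ask a reflexive dcpo to have a least element, and the next result shows that there was no need to. We will apply it to open subsets of a given model. The two test functions in its proof are familiar from the theory of fixed points in ordered sets \citep{Mar76} and from the classification of Cartesian closed categories of domains \citep{Jun89}.

\begin{proposition}\label{PropBottom}
Every reflexive dcpo has a least element.
\end{proposition}
\begin{proof}
Let $R$ be a reflexive dcpo. Every continuous $h:R\to R$ has a fixed point, namely $ww$ for $w=\lam(y\mapsto h(yy))$.

We first show that every non-empty chain in $R$ has a lower bound. Otherwise, passing to a coinitial subset, we find a decreasing family $(c_\alpha)_\alpha$ which is indexed by an ordinal and has no lower bound. Put $h(y)=c_\alpha$, where $\alpha$ is least with $y\nleq c_\alpha$. The map $h$ is monotone, and it is continuous because each $\downc c_\alpha$ is closed. But $y\nleq h(y)$ for all $y$, so $h$ has no fixed point. By Zorn's Lemma, every element of $R$ is therefore above a minimal element.

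Let $M$ be the set of minimal elements, and suppose that it has at least two members. If each $y\in R$ is above just one of them, choose distinct $a,b\in M$, and send $\upc a$ to $b$ and everything else to $a$. This map is constant on directed sets and has no fixed point, which is impossible. So there are distinct $a,b\in M$ with a common upper bound $t$. Define
\[
f(y)=\begin{cases}
b&\text{if $y\in M$ and $yy=a$,}\\
a&\text{if $y\in M$ and $yy\neq a$,}\\
t&\text{if $y\notin M$.}
\end{cases}
\]
This map is monotone. It is continuous, because a directed subset of $M$ is a singleton. Choose $w\in M$ below $\lam(f)$. Then $ww\le f(w)$, and $f(w)$ is minimal, so $ww=f(w)$. This contradicts the definition of $f$. Hence $M$ is a singleton.
\end{proof}

\section{A hidden distributive lattice}\label{SecLattice}

Throughout this section $D$ is a reflexive dcpo with core $\core$. We call $p\in\core$ \emph{prime} if there is some $c\in D$ such that $p\nleq c$, but $q\le c$ for all $q\in\core$ with $q<p$. By Lemma~\ref{LemCore}(2), $p_*:=pc$ is then the largest element of $\core$ strictly below $p$, and
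\[
\upc p=\{y\in D\mid py\nleq c\}.
\]
Hence $\upc p$ is open. We write $\Pi$ for the ordered set of primes.

\begin{lemma}\label{LemEnough}
Every $k\in\core$ is the supremum in $D$ of the primes below it.
\end{lemma}
\begin{proof}
Let $c\in D$ with $k\nleq c$. We have to find a prime below $k$ which is not below $c$, and any minimal element of
\[
Q=\{q\in\core\mid q\le k,\ q\nleq c\}
\]
will do. So suppose that $Q$ has no minimal element. By an antichain we mean here a subset of $Q$ no two members of which have a common lower bound in $Q$. For a maximal antichain $A$ put
\[
C_A=\{y\in D\mid ky\le c\text{ or }ky\le a\text{ for some }a\in A\}.
\]
These sets have three properties.

\emph{(i) $C_A$ is closed.} It is clearly down-closed. Let $Y\subseteq C_A$ be directed. If $ky\le c$ for all $y\in Y$, then $k(\bigvee Y)\le c$. Otherwise take $y_0\in Y$ with $ky_0\in Q$. For each $y\ge y_0$ in $Y$, the element $ky$ is below some $a\in A$. All these $a$ are above $ky_0$, so they coincide. Hence $k(\bigvee Y)\le a$.

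\emph{(ii) Below each $q\in Q$ there is some $r\in Q\cap C_A$.} By maximality of $A$ there are $a\in A$ and $r\in Q$ below both $q$ and $a$, and $kr=r$. Since the sets $C_A$ are down-closed, the same assertion follows for finite intersections of them.

\emph{(iii) If $y$ lies in every $C_A$, then $ky\le c$.} Otherwise $ky\in Q$, so there is $q\in Q$ with $q<ky$. Take a maximal antichain $A$ containing $q$. From $ky\le a\in A$ we would get $a=q$, which is absurd. So $y\notin C_A$.

For each finite intersection $C$ of sets $C_A$, let $f_C$ be the cut of $y\mapsto ky$ to $y\mapsto(ky)c$ on $C$. By (iii) and Lemma~\ref{LemCut}, the maps $f_C$ form a directed family with supremum $\ap(k)$. Since $k\le\lam(\ap(k))$,
\[
k=k\,\lam(\ap(k))=\bigvee_C k\,\lam(f_C).
\]
Hence $k\,\lam(f_C)\in Q$ for some $C$. By (ii) there is $r\in Q\cap C$ with $r\le k\,\lam(f_C)\le\lam(f_C)$. But then $r=rr\le f_C(r)=(kr)c\le c$, a contradiction.
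\end{proof}

\begin{lemma}\label{LemFinite}
There are only finitely many primes below each prime $p$.
\end{lemma}
\begin{proof}
Consider the dcpo $P=\core\cap\downc p$. For $Y\subseteq\Pi\cap P$ define $\varphi_Y:P\to P$ by $\varphi_Y(q)=q_*$ for $q\in Y$ and $\varphi_Y(q)=q$ otherwise. Then
\[
q<q'\quad\text{implies}\quad\varphi_Y(q)\le q\le\varphi_Y(q').
\]
So $\varphi_Y$ is monotone. To see that it is continuous, let $Z\subseteq P$ be directed with supremum $z\notin Z$. Then $z$ is not prime, so $\varphi_Y(z)=z$. Moreover, each $q\in Z$ is strictly below some $q'\in Z$, and so $\bigvee\varphi_Y(Z)=z$ too.

Put $f_Y(y)=\varphi_Y(py)$ for $y\in D$. As $Y$ runs through the cofinite subsets of $\Pi\cap P$, the maps $f_Y$ form a directed family with supremum $\ap(p)$. Since $p\le\lam(\ap(p))$ and $\upc p$ is open, we have $p\le\lam(f_Y)$ for some cofinite $Y$. Any $q\in Y$ would satisfy $q=pq\le f_Y(q)=q_*$. Hence $Y$ is empty.
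\end{proof}

\begin{lemma}\label{LemJoin}
Every finite down-closed subset $\Sigma$ of $\Pi$ has a supremum $m_\Sigma$ in $D$, and $m_\Sigma\in\core$.
\end{lemma}
\begin{proof}
We argue by induction on the size of $\Sigma$. Let $R$ be the set of upper bounds of $\Sigma$ in $D$. It is open, contains $\tK$ and $\tS$, and is closed under application. For $y\in D$ put $\Sigma_y=\Sigma\cap\downc y$. If $y\notin R$, then $\Sigma_y$ is a proper down-closed subset of $\Sigma$, so $m_{\Sigma_y}$ exists. We extend each continuous $h:R\to R$ to $D$ by
\[
\hat h(y)=\begin{cases}h(y)&\text{if }y\in R,\\ m_{\Sigma_y}&\text{if }y\notin R.\end{cases}
\]
In both cases $\hat h(y)$ is an upper bound of $\Sigma_y$, and it follows that $\hat h$ is monotone. It is continuous since, for directed $Y\subseteq D$, we have $\Sigma_y=\Sigma_{\bigvee Y}$ for all sufficiently large $y\in Y$. The assignment $h\mapsto\hat h$ is continuous as well.

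Let $p\in\Sigma$ and $y\in D$. Every prime below $py$ belongs to $\Sigma_y$, so $py\le\hat h(y)$ by Lemma~\ref{LemEnough}. By Lemma~\ref{LemCore}(4), $p\le\lam(\hat h)$. Therefore $\lam(\hat h)\in R$, and the maps
\[
R\to[R\to R],\ x\mapsto\ap(x)|_R\qquad\text{and}\qquad[R\to R]\to R,\ h\mapsto\lam(\hat h)
\]
make $R$ a reflexive dcpo. By Proposition~\ref{PropBottom}, $R$ has a least element $m_\Sigma$. It lies in $\core$ because $R$ contains $\tK$, $\tS$ and $m_\Sigma m_\Sigma$.
\end{proof}

\begin{theorem}\label{ThmLattice}
The core of a reflexive dcpo is a totally algebraic lattice. More precisely, $k\mapsto\Pi\cap\downc k$ is an isomorphism $\core\cong\Down(\Pi)$, and all principal down-sets of $\Pi$ are finite. In particular, $\core$ has a largest element.
\end{theorem}
\begin{proof}
The map is an order-embedding by Lemma~\ref{LemEnough}. By Lemma~\ref{LemFinite}, each down-set $\Delta\subseteq\Pi$ is the directed union of the finite down-sets $\Sigma\subseteq\Delta$. So $m_\Delta=\bigvee_\Sigma m_\Sigma$ exists, belongs to $\core$, and is the supremum of $\Delta$.

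It remains to show that each prime $p\le m_\Delta$ lies in $\Delta$. As $\upc p$ is open, $p\le m_\Sigma$ for some finite down-set $\Sigma\subseteq\Delta$. As in the previous proof, the map $f(y)=m_{\Sigma_y}$ is continuous and $\lam(f)$ is an upper bound of $\Sigma$. Hence $p\le\lam(f)$, and $p=pp\le f(p)=m_{\Sigma_p}$. If $p\notin\Sigma$, the right hand side is below $p_*$, which is impossible.
\end{proof}

\section{The least closed term}\label{SecTerm}

It turns out that the top of the core is definable. Let $\tE$ be a closed term testing equality of numerals: $\tE\,\num n\,\num l$ is convertible to $\tT$ if $n=l$, and to $\tF$ otherwise. With a fixed point combinator we find closed terms $\tJ$ and $\tL$ such that
\begin{align}
\tJ e&=_\beta e\,\bigl(e\,\bigl(e\,\tI\,(\tJ e(\tJ e))\bigr)\,\tK\bigr)\,\tS,\label{EqJ}\\
\tL\,b\,f\,z&=_\beta b\,z\,\bigl(f\,z\,(\tL\,b\,f\,(\suc\,z))\bigr).\label{EqL}
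\end{align}
Now put
\[
\tB=\lambda z.\tJ(\tE zz)\qquad\text{and}\qquad\tU=\tL\,\tB\,\tF\,\num 0.
\]
Since $\tJ\tT=_\beta\tI$, we have $\tB\,\num n=_\beta\tI$ for every $n$. So $\tU$ is a loop which checks, for one number after the other, that it is equal to itself. The other branches of \eqref{EqJ} are never taken. They are there for the sake of the following observation.

\begin{lemma}\label{LemJ}
In every ordered model, $e\le\tT$ and $e\le\tF$ together imply $\tJ e\in\core$.
\end{lemma}
\begin{proof}
We have $eab\le a$ and $eab\le b$ for all $a,b$. Hence \eqref{EqJ} gives, in turn, $\tJ e\le\tS$, $\tJ e\le\tK$ and $\tJ e\le\tJ e(\tJ e)$.
\end{proof}

We say that an ordered model \emph{admits truncation} if $\tB$ is the supremum of a directed set of elements $b$, each of which satisfies $b\,\num n\le k$ for some $n\in\N$ and some $k\in\core$. From now on we fix a non-principal ultrafilter $\fru$ on $\N$.

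\begin{proposition}\label{PropTrunc}
Every reflexive dcpo admits truncation.
\end{proposition}
\begin{proof}
For $A\in\fru$, let $C_A$ be the closure of $\{\num n\mid n\in A\}$. The intersection of these sets is the set of limit points of the sequence of numerals along $\fru$. Let $z$ be such a limit point.

The closed set $\{x\mid\tE xx\le\tT\}$ contains all numerals, so $\tE zz\le\tT$. For each $n$, the closed set $\{x\mid\tE\,\num n\,x\le\tF\}$ contains $\num l$ for all $l\neq n$, and so it contains $z$. Therefore the closed set $\{x\mid\tE xz\le\tF\}$ contains all numerals, and we obtain $\tE zz\le\tF$ as well. By Lemma~\ref{LemJ}, $\tB z\in\core$.

Let $m$ be the largest element of $\core$, which exists by Theorem~\ref{ThmLattice}. Then $m(\tB x)\le\tB x$ for all $x\in D$, and we have just seen that equality holds on $\bigcap_AC_A$. Let $f_A$ be the cut of $\ap(\tB)$ to $x\mapsto m(\tB x)$ on $C_A$. By Lemma~\ref{LemCut}, and since $\tB$ is an abstraction, the elements $\lam(f_A)$ form a directed set with supremum $\lam(\ap(\tB))=\tB$. For $n\in A$ we have $\lam(f_A)\,\num n=m(\tB\,\num n)\le m$.
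\end{proof}

\begin{theorem}\label{ThmLeast}
Let $D$ be an ordered model which admits truncation, for instance a reflexive dcpo. Then $\tU$ is the largest element of the core, and hence the least of all closed terms. Moreover, for every closed term $\Phi$,
\begin{equation}\label{EqLoop}
\tL\,\tB\,\Phi\,\num 0=\bigvee_{n\in\N}\Phi_0(\Phi_1(\cdots(\Phi_{n-1}\tU)\cdots)),\qquad\text{where }\Phi_i=\Phi\,\num i,
\end{equation}
and the sequence on the right is increasing.
\end{theorem}
\begin{proof}
Let $b$ belong to a directed set as in the definition of truncation, with $b\,\num n\le k\in\core$. For all $i$ we have $b\,\num i\le\tB\,\num i=\tI$. So \eqref{EqL} gives $\tL\,b\,\Phi\,\num i\le\Phi_i(\tL\,b\,\Phi\,\num{i+1})$. It also gives $\tL\,b\,\Phi\,\num n\le k$, since $ky\le k$ for all $y$. Hence
\begin{equation}\label{EqBound}
\tL\,b\,\Phi\,\num 0\le\Phi_0(\Phi_1(\cdots(\Phi_{n-1}k)\cdots)).
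\end{equation}
By continuity, $\tL\,\tB\,\Phi\,\num 0$ is the supremum of the left hand sides.

Take first $\Phi=\tF$, so that $\Phi_i=\tI$. Then $\tU$ is a supremum of elements each of which lies below some member of $\core$. So $\tU$ is below every closed term, and in particular below $\tK$, $\tS$ and $\tU\tU$. Thus $\tU\in\core$. Being a closed term, $\tU$ is above every element of $\core$.

For general $\Phi$, \eqref{EqBound} and $k\le\tU$ now give ``$\le$'' in \eqref{EqLoop}. The other inequality follows from $\tL\,\tB\,\Phi\,\num 0=\Phi_0(\cdots(\Phi_{n-1}(\tL\,\tB\,\Phi\,\num n))\cdots)$ and $\tU\le\tL\,\tB\,\Phi\,\num n$. The sequence increases because $\tU\le\Phi_n\tU$.
\end{proof}

For instance, all these models satisfy $\tU M=\tU$ for every closed term $M$. Formula \eqref{EqLoop} allows us to produce much more complicated equations. Fix a recursive relation $R\subseteq\N\times\N$ for which
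\[
\Inf=\{e\mid R(e,n)\text{ holds for infinitely many }n\}
\]
is $\Pi^0_2$-complete. One may let $R(e,n)$ say that the $e$-th recursively enumerable set receives a new element at stage $n$. Put $\tP=\lambda zs.s\,\tT z$, so that $\tP z\tT=_\beta\tT$ and $\tP z\tF=_\beta z$. From $e$ we can compute a closed term $\Phi^e$ such that $\Phi^e\,\num n$ is convertible to $\tP$ if $R(e,n)$ holds, and to $\tI$ otherwise. Finally, put
\[
M_e=\tL\,\tB\,\Phi^e\,\num 0\qquad\text{and}\qquad N=\tL\,\tB\,(\tK\tP)\,\num 0.
\]

\begin{theorem}\label{ThmHard}
Let $D$ be an ordered model which admits truncation and has more than one element. Then $M_e=N$ holds in $D$ if and only if $e\in\Inf$.
\end{theorem}
\begin{proof}
Write $\tP^j\tU$ for the result of applying $\tP$ to $\tU$ $j$ times. By \eqref{EqLoop}, $N=\bigvee_j\tP^j\tU$, and so $N=\tP N$. Again by \eqref{EqLoop}, $M_e=N$ if $e\in\Inf$, and otherwise $M_e=\tP^j\tU$ for some $j$.

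Suppose that $\tP^j\tU=N=\tP^jN$. Applying both sides $j$ times to $\tF$, we get $\tU=N$. Hence $\tT=N\tT=\tU\tT\le\tU\le\tF$. But then $x=\tT xy\le\tF xy=y$ for all $x,y\in D$, and $D$ has only one element.
\end{proof}

\begin{corollary}\label{CorMain}
The set of equations valid in all members of a non-empty class of non-trivial models admitting truncation is $\Pi^0_2$-hard. In particular, the theory of a non-trivial reflexive dcpo is not recursively enumerable, and it differs from $\lambda\beta$, $\lambda\beta\eta$, $\mathcal H$ and $\mathcal H\eta$.
\end{corollary}
\begin{proof}
The reduction in Theorem~\ref{ThmHard} does not depend on the model. A $\Pi^0_2$-hard set is not $\Sigma^0_2$. The first two theories listed are recursively enumerable. The other two are generated over them by the equations between closed unsolvable terms. These equations form a $\Pi^0_1$ set, so both theories are $\Sigma^0_2$.
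\end{proof}

\begin{remark}
Passing from one model to all of them does not help, then. The set of $e$ with $M_e=_{\beta\eta}N$ is recursively enumerable, and it is contained in $\Inf$ because $D_\infty$ validates $\lambda\beta\eta$. So it is a proper subset, and some equation $M_e=N$ holds in every reflexive dcpo without being provable in $\lambda\beta\eta$. I do not know whether the set of equations valid in all reflexive dcpos is itself $\Pi^0_2$.
\end{remark}

\section{Continuous metric spaces, and stable models}\label{SecMetric}

One might hope to escape Corollary~\ref{CorMain} by changing the morphisms. Among metric domains, for example, the cuts of Lemma~\ref{LemCut} are in general not contractions. We will see that the distance to a set of numerals can do their job.

We recall what is needed about approach spaces from \citep{Low97} and \citep[Sections 1, 4 and 8]{Hof10}. An approach space $X$ is given by numbers $a(\frx,x)\in[0,\infty]$ which measure how far the ultrafilter $\frx$ is from converging to $x$. In a binary product, this number is the maximum of the numbers for the two projections. For the space $[0,\infty]$ one has the following facts.
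\begin{itemize}
\item Its underlying topology is the Scott topology of the usual order.
\item The contractions $X\to[0,\infty]$ are closed under binary minima and under addition of constants. If such a contraction $\varphi$ is at most $t$ on some member of $\frx$, then $\varphi(x)\le t+a(\frx,x)$.
\item For $Z\subseteq X$, the distance $\delta(-,Z):X\to[0,\infty]$ is a contraction which vanishes on $Z$, and $a(\frx,x)=\sup_{Z\in\frx}\delta(x,Z)$.
\end{itemize}
A continuous metric space is an injective approach space or, equivalently, a retract of a power of $[0,\infty]$. Its underlying space is therefore a continuous lattice with its Scott topology, and contractions between such spaces preserve directed suprema.

By \citep[Section 8]{Hof10}, the continuous metric spaces are closed under products and exponentials in the category of approach spaces. The order of $X^X$ is the pointwise one. Indeed, $f\le g$ holds pointwise precisely when $f$ and $g$ combine to a contraction $2\times X\to X$, where $2$ is the Sierpi\'nski space. Directed suprema in $X^X$ are pointwise too, since the evaluation maps are contractions. A \emph{reflexive} continuous metric space, given by contractions $\ap:X\to X^X$ and $\lam:X^X\to X$ with $\ap\cdot\lam=1$, is thus an ordered model.

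\begin{theorem}\label{ThmMetric}
Every reflexive continuous metric space admits truncation.
\end{theorem}
\begin{proof}
Since $X$ is a complete lattice, the proof of Lemma~\ref{LemCore}(3) shows that its core has a largest element $m$. Choose contractions $i:X\to[0,\infty]^I$ and $r:[0,\infty]^I\to X$ with $r\cdot i=1$. For $A\in\fru$ put $\delta_A=\delta(-,\{\num n\mid n\in A\})$. Let $\frx$ be the image of $\fru$ under $n\mapsto\num n$, and put
\[
\rho(z)=a(\frx,z)=\sup_{A\in\fru}\delta_A(z).
\]

The contraction $z\mapsto i(\tE zz)$ has the value $i(\tT)$ on all numerals, so $i(\tE zz)\le i(\tT)+\rho(z)$ in each coordinate. Next, let $\frw$ be the image of $\fru\otimes\fru$ under $(n,l)\mapsto(\num n,\num l)$. Both projections of $\frw$ are equal to $\frx$, so that $a(\frw,(z,z))=\rho(z)$ in $X\times X$. The set $\{(\num n,\num l)\mid n\neq l\}$ belongs to $\frw$, and on it the contraction $(z,z')\mapsto i(\tE zz')$ has the value $i(\tF)$. Hence $i(\tE zz)\le i(\tF)+\rho(z)$. With $t=\min(i(\tT),i(\tF))$ we have shown that
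\[
i(\tE zz)\le t+\rho(z).
\]
The element $r(t)$ is below $\tT$ and $\tF$, so $\tJ\,r(t)\le m$ by Lemma~\ref{LemJ}. The endomap $u\mapsto i(\tJ\,r(u))$ of $[0,\infty]^I$ is a contraction, and therefore does not increase the underlying distance $\sup_j\max(v_j-u_j,0)$. We conclude that
\begin{equation}\label{EqMetric}
i(\tB z)\le i(\tJ\,r(t))+\rho(z)\le i(m)+\rho(z)\qquad\text{for all }z\in X.
\end{equation}

Now consider the contractions
\[
f_A(z)=r\bigl(\min(i(\tB z),\,i(m)+\delta_A(z))\bigr)\qquad(A\in\fru).
\]
They form a directed family, and by \eqref{EqMetric} its supremum is $\ap(\tB)$. Moreover $f_A(\num n)\le m$ for $n\in A$. So the elements $\lam(f_A)$ are as required.
\end{proof}

Where finite approximations do exist, the ultrafilter can be replaced by the pigeonhole principle. For the use of such approximations to study reduction, compare \citep{Sel03}.

\begin{proposition}\label{PropFinite}
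Let $D$ be an ordered model in which $\tI$ is the supremum of a directed set of elements $p$ with $\{px\mid x\in D\}$ finite. Then $D$ admits truncation.
\end{proposition}
\begin{proof}
The elements $b=\lambda z.\tB(pz)$ form a directed set with supremum $\lambda z.\tB(\tI z)=\tB$. Given $p$, there are $n\neq l$ with $p\,\num n=p\,\num l$. This element $x$ is below both $\num n$ and $\num l$, since $p\le\tI$. So $\tE xx\le\tT$ and $\tE xx\le\tF$, and $b\,\num n=\tB x\in\core$ by Lemma~\ref{LemJ}.
\end{proof}

This applies to the stable models \citep{Ber78} and to the strongly stable ones \citep{BE91}, whose underlying ordered sets are dI-domains. For a finite down-closed set $\Sigma$ of complete primes of a dI-domain, the map $p_\Sigma(x)=\bigvee(\Sigma\cap\downc x)$ has finite image and is a morphism in either category. In the stable order these maps form a directed family whose supremum is the identity. So the elements $\lam(p_\Sigma)$ satisfy the hypothesis of Proposition~\ref{PropFinite}. Together with Theorem~\ref{ThmMetric} and Corollary~\ref{CorMain}, this completes the proof of Theorem~A.

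\section{With sequences only}\label{SecSequences}

An \emph{$\omega$-cpo} is an ordered set with a least element in which increasing sequences have suprema. A map is \emph{$\omega$-continuous} if it is monotone and preserves these suprema, and we write $[D\to D]_\omega$ for the $\omega$-cpo of such endomaps. The proof of Lemma~\ref{LemEnough} cuts along all maximal antichains at once. This suggests that we look for a model whose core contains an atomless Boolean algebra in which countably many cuts are never enough.

As in \citep{DHP95}, we will place the terms as maximal elements in the first stage of an inverse limit. The difficulty is that a function represents a given term only if it passes infinitely many tests, and this has to be recognised $\omega$-continuously. We achieve this with a Boolean-valued version of Scott's representation of $\lambda$-theories in presheaves \citep{Sco80}.

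Let $A$ be the set of $\beta\eta$-classes of terms over a supply of $\aleph_1$ variables. A variable $v$ is \emph{fresh} for $P\in A$ if it is not free in some representative of $P$, and then $P=\lambda v.Pv$. Any countably many elements of $A$ have a common fresh variable. In particular, $P$ is determined by the map $a\mapsto Pa$.

Let $V$ be a set of cardinality $(2^{\aleph_0})^+$, whose members we call \emph{indeterminates}. A \emph{condition} is a partial function $V\to A$ with countable domain, and $s\le t$ means that $s$ extends $t$. The conditions form a dense subset of the non-zero elements of a complete Boolean algebra $\Bool$. Every decreasing sequence of conditions has a lower bound. Every family of pairwise incompatible conditions has at most $2^{\aleph_0}$ members \citep[Lemma VII.6.10]{Kun80}, so each element of $\Bool$ is a join of at most $2^{\aleph_0}$ conditions. Consequently, given $\aleph_1$ elements of $\Bool$, there is an indeterminate $y$ which none of them \emph{mentions}: if $p$ is one of them and $s\le p$, then $s\setminus y\le p$. Here $s\setminus y$ is $s$ with $y$ removed from its domain.

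A \emph{partial element} is a family $x=(x_a)_{a\in A}$ of pairwise disjoint elements of $\Bool$. We say that $x$ has the value $a$ on $q$ if $q\le x_a$. We put
\[
|x|=\bigvee_ax_a,\qquad(x\res q)_a=x_a\wedge q,\qquad(xz)_c=\bigvee_{ab=c}x_a\wedge z_b,\qquad\eqv{x}{z}=\bigvee_ax_a\wedge z_a,
\]
and call $|x|$ the \emph{extent} of $x$. Note that $|xz|=|x|\wedge|z|$. Partial elements are ordered componentwise, so that $x\le z$ if and only if $x=z\res|x|$.

Each $a\in A$ is regarded as the partial element with value $a$ on $1$. Each indeterminate $y$ is regarded as the partial element with $y_a=\{(y,a)\}$. A \emph{polynomial} is an expression built from these by application, and it denotes a partial element of extent $1$. Combinatory abstraction turns a polynomial $Q$ into a polynomial $\lambda y.Q$ which does not contain $y$ and satisfies $(\lambda y.Q)y=Q$.

Let $X$ be the set of those partial elements $x$ for which there is a countable set $\calQ$ of polynomials with the following property:
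\begin{equation}\label{EqMatch}
\text{for all non-zero $r_1,r_2\le|x|$ there is $Q\in\calQ$ such that $\eqv{x}{Q}$ meets both $r_1$ and $r_2$.}
\end{equation}
The set $X$ contains the polynomials and is closed under restriction. It is closed under application: apply \eqref{EqMatch} to the first factor, shrink $r_1$ and $r_2$ accordingly, and then apply it to the second. It is also closed under suprema of increasing sequences $(x^n)_n$, since non-zero $r_1,r_2\le\bigvee_n|x^n|$ both meet a single $|x^n|$.

\begin{lemma}\label{LemRep}
Let $r\in\Bool$. Suppose that $g$ assigns to each $z\in X$ with $|z|\le r$ an element $g(z)\in X$ of the same extent, and that $g(z\res q)=g(z)\res q$ for all $q$. Then there is a unique $x\in X$ with $|x|=r$ and $g(z)=xz$ for all such $z$.
\end{lemma}
\begin{proof}
For $a\in A$ put $u^a=g(a\res r)$. Since $z\res z_a=a\res z_a$, we have
\begin{equation}\label{EqLocal}
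g(z)\res z_a=u^a\res z_a .
\end{equation}
For $P\in A$ put $x_P=r\wedge\bigwedge_{a}u^a_{Pa}$. These elements are pairwise disjoint, because $P$ is determined by the map $a\mapsto Pa$. For the same reason, $x$ is the only possible solution. By \eqref{EqLocal}, both $g(z)$ and $xz$ have the value $Pa$ on $x_P\wedge z_a$. So it remains to show that $|x|=r$ and that $x\in X$.

Choose an indeterminate $y$ which is mentioned neither by $r$ nor by any $u^a_c$. Put $w=g(y\res r)$, and let $\calQ$ satisfy \eqref{EqMatch} for $w$. Call a condition $t\le r$ \emph{good} if it is undefined at $y$ and defined at all other indeterminates occurring in $\calQ$. For each condition $s\le r$, the condition $s\setminus y$ has a good extension, and all its good extensions are compatible with $s$. Furthermore, for each $a\in A$, every good condition has a good extension on which $u^a$ has a value.

For good $t$ and $Q\in\calQ$, the polynomial $\lambda y.Q$ has a value $Q_t\in A$ on $t$. Write $t[a]=t\cup\{(y,a)\}$. On $t[a]$, the polynomial $Q$ has the value $Q_ta$, and $w$ agrees with $u^a$ by \eqref{EqLocal}.

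\emph{The extent of $x$ is $r$.} It suffices to show that every good $s$ has a good extension below some $x_P$. Choose a variable $v$ fresh for all $Q_s$ with $Q\in\calQ$. Choose a good $t\le s$ on which $u^v$ has a value $c$, and put $P=\lambda v.c$. Let $a\in A$, and let $t'\le t$ be any good condition on which $u^a$ has a value $c'$. Applying \eqref{EqMatch} to $t'[v]$ and $t'[a]$, we find $Q\in\calQ$ with
\[
Q_sv=c\qquad\text{and}\qquad Q_sa=c'.
\]
The first equation gives $Q_s=P$, so $c'=Pa$. Every condition below $t$ is compatible with some such $t'$, and therefore $t\le u^a_{Pa}$. As $a$ was arbitrary, $t\le x_P$.

\emph{The element $x$ belongs to $X$.} Let $r_1,r_2\le r$ be non-zero. By the previous step there are good conditions $t_i$ which meet $r_i$ and on which $x$ has values $P_i$, for $i=1,2$. Choose $v$ fresh for $P_1$, $P_2$ and all $Q_{t_1}$, $Q_{t_2}$ with $Q\in\calQ$. On $t_i[v]$ the element $w$ has the value $P_iv$. So \eqref{EqMatch} provides $Q\in\calQ$ with $Q_{t_i}v=P_iv$, and hence $Q_{t_i}=P_i$, for both $i$. Thus $t_i\le\eqv{x}{\lambda y.Q}$. The set $\{\lambda y.Q\mid Q\in\calQ\}$ therefore satisfies \eqref{EqMatch} for $x$.
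\end{proof}

We now record the extent twice. In this way the tests on a function can be carried out on elements which contain no information about terms. Let
\[
D_0=\{(p,p',x)\in\Bool\times\Bool\times X\mid |x|=p\wedge p'\},
\]
ordered componentwise. This is an $\omega$-cpo, with componentwise suprema of increasing sequences. Two comparable elements with the same first two components are equal. In particular the elements $\tilde a=(1,1,a)$, for $a\in A$, are maximal. The application
\[
(p,p',x)(q,q',z)=(p\wedge q,\,p'\wedge q',\,xz)
\]
is $\omega$-continuous, and so it defines an $\omega$-continuous map $\iota:D_0\to[D_0\to D_0]_\omega$.

\begin{proposition}\label{PropProjection}
There is an $\omega$-continuous map $\pi:[D_0\to D_0]_\omega\to D_0$ with $\pi\cdot\iota=1$ and $\iota\cdot\pi\le1$.
\end{proposition}
\begin{proof}
Let $f\in[D_0\to D_0]_\omega$ have components $f_1,f_2,f_3$. The set
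\[
\{p\in\Bool\mid q\le f_1(q,0,0)\text{ for all }q\le p\}
\]
is down-closed, and it is closed under joins because $f_1$ is monotone. Let $\gamma(f)$ be its largest element. Define $\gamma'(f)$ in the same way, using $f_2(0,q,0)$, and put $r=\gamma(f)\wedge\gamma'(f)$.

For $z\in X$ with $|z|\le r$, the element $d_z=(|z|,|z|,z)$ is above $(|z|,0,0)$ and $(0,|z|,0)$. So $f_3(d_z)$ has extent at least $|z|$, and we put $g(z)=f_3(d_z)\res|z|$. Monotonicity of $f$ gives $g(z\res q)=g(z)\res q$. With $x$ as in Lemma~\ref{LemRep}, we define
\[
\pi(f)=(\gamma(f),\gamma'(f),x).
\]
The uniqueness in Lemma~\ref{LemRep} shows that $\pi$ is monotone and that $\pi\cdot\iota=1$. For $d=(q,q',z)$ we have $\gamma(f)\wedge q\le f_1(\gamma(f)\wedge q,0,0)\le f_1(d)$, and likewise $\gamma'(f)\wedge q'\le f_2(d)$. Moreover $xz=g(z\res r)\le f_3(d)$, since $d_{z\res r}\le d$. Hence $\iota(\pi(f))\le f$.

Let now $f$ be the supremum of an increasing sequence $(f^n)_n$. To see that $\pi(f)=\bigvee_n\pi(f^n)$ it is enough to compare the first two components. By symmetry, we only need $\gamma(f)\le\bigvee_n\gamma(f^n)$. Suppose that $0\neq p\le\gamma(f)$ is disjoint from every $\gamma(f^n)$, and put $\varphi_n(q)=q\wedge f^n_1(q,0,0)$. Each $\varphi_n$ is monotone.

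Given $n$ and a non-zero $q\le p$, we have $q\nleq\gamma(f^n)$. So there is $q'\le q$ for which $q''=q'\wedge\neg\varphi_n(q')$ is non-zero, and then $\varphi_n(q'')\le q''\wedge\varphi_n(q')=0$. We can therefore choose conditions $p\ge s_0\ge s_1\ge\cdots$ with $\varphi_n(s_n)=0$. Their union is a condition $s$ with $\varphi_n(s)=0$ for all $n$. But $s\le\gamma(f)$ gives $\bigvee_n\varphi_n(s)=s\neq0$, a contradiction.
\end{proof}

\begin{theorem}\label{ThmOmega}
There is an $\omega$-cpo $D\cong[D\to D]_\omega$ whose theory is exactly $\lambda\beta\eta$.
\end{theorem}
\begin{proof}
Scott's inverse limit construction works for $\omega$-cpos and any initial embedding--projection pair \citep{SP82}. Applied to $(\iota,\pi)$, it gives an $\omega$-cpo $D$ with an isomorphism $\ap:D\to[D\to D]_\omega$. It also gives $\omega$-continuous maps $\epsilon:D_0\to D$ and $\varrho:D\to D_0$ such that
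\[
\varrho\cdot\epsilon=1,\qquad\epsilon\cdot\varrho\le1\qquad\text{and}\qquad\epsilon(d)\,u=\epsilon(d\,\varrho(u))\quad\text{for all }d\in D_0,\ u\in D.
\]
In particular, $\epsilon$ preserves application. Since $\ap$ is an isomorphism, $D$ validates $\lambda\beta\eta$, and its elements can be compared by applying them to arguments.

In $D_0$ we have $\tilde\tK dd'\le d$ and $\tilde\tS dd'd''=dd''(d'd'')$. Hence, for $u,v,w\in D$,
\[
\epsilon(\tilde\tK)\,uv\le\epsilon\varrho(u)\le u\qquad\text{and}\qquad\epsilon(\tilde\tS)\,uvw=\epsilon\varrho(u)\,\epsilon\varrho(w)\,\bigl(\epsilon\varrho(v)\,\epsilon\varrho(w)\bigr)\le uw(vw).
\]
So $\epsilon(\tilde\tK)\le\tK$ and $\epsilon(\tilde\tS)\le\tS$ in $D$. Every closed term $M$ is convertible to one built from $\tK$ and $\tS$, and $a\mapsto\epsilon(\tilde a)$ preserves application. Therefore $\epsilon(\tilde M)\le M$. As $\tilde M$ is maximal in $D_0$, this gives $\varrho(M)=\tilde M$. Closed terms with the same value in $D$ are thus equal in $A$, that is, $\beta\eta$-convertible.
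\end{proof}

To complete the proof of Theorem~B we keep the $\omega$-cpo and change the retraction.

\begin{corollary}
There is a reflexive $\omega$-cpo whose theory is exactly $\lambda\beta$.
\end{corollary}
\begin{proof}
On the $\omega$-cpo of Theorem~\ref{ThmOmega} put $\ap'(u)(v)=u\,\tI\,v\,\tI$ and $\lam'(f)=\lambda k.k(\lambda xd.f(x))$. Then $\ap'\cdot\lam'=1$. The new value of a term $M$ is the old value of $M^*$, where
\[
x^*=x,\qquad(MN)^*=M^*\,\tI\,N^*\,\tI,\qquad(\lambda x.M)^*=\lambda k.k(\lambda xd.M^*),
\]
with fresh variables $k$ and $d$. So we have to show that $M^*=_{\beta\eta}N^*$ implies $M=_\beta N$.

Each $M^*$ belongs to the class $t$ of the grammar
\[
t::=x\mid\lambda k.kf\mid u\,\tI,\qquad f::=\lambda xd.t,\qquad a::=f\mid\tI f\mid t\,\tI,\qquad u::=at\mid\lambda d.t,
\]
where $k$ is not free in $f$ and $d$ is not free in $t$. These terms contain no $\eta$-redex. Their only $\beta$-redexes are of the forms $(\lambda k.kf)\,\tI$, $\tI f$, $ft$ and $(\lambda d.t)\,\tI$, and each class is closed under contracting them. Let $t^\circ$ be obtained from $t$ by erasing the displayed occurrences of $\tI$, of $\lambda k.k$ and of $\lambda d$. Then $(M^*)^\circ=M$. Contracting a redex $ft$ performs a $\beta$-step on the erasure, and contracting any other redex leaves the erasure unchanged. By the Church--Rosser theorem $M^*$ and $N^*$ have a common reduct, and its erasure is a common $\beta$-reduct of $M$ and $N$.
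\end{proof}

\begin{remark}
In the model of Theorem~\ref{ThmOmega}, the elements $\epsilon(q,0,0)$ and $\epsilon(0,q,0)$ with $q\in\Bool$ satisfy the three inequalities which define the core. They form two copies of the atomless algebra $\Bool$. No element of the core is above both copies, since its image under $\varrho$ would be maximal and below both $\tilde\tK$ and $\tilde\tS$. So it is precisely Theorem~\ref{ThmLattice} which fails for $\omega$-cpos.
\end{remark}

\end{document}
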